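\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\I{\mathcal{I}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[]{Brownian images of positive volume\\ can be nowhere dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\colon\R^N\to\R^d$ be fractional Brownian motion of index $H$, with $Hd<N$. We show that if a compact set $E$ has positive capacity for the kernel $\phi(r)r^{-Hd}$, where $\phi$ is monotone and $\int_0 dr/(r\phi(r))<\infty$, then $X(E)$ covers an open set, and that this integral test is sharp. In particular positive $Hd$-capacity does not suffice, even for linear Brownian motion. This answers a question going back to Pitt (1978) and Kahane (1985).
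\end{abstract}

\maketitle

\section{Introduction}

Let $X\colon\R^N\to\R^d$ be fractional Brownian motion of index $H\in(0,1)$. This is the continuous centered Gaussian field with $X_0=0$ whose coordinates are independent and satisfy $\E(X^i_s-X^i_t)^2=|s-t|^{2H}$. The case $N=d=1$, $H=1/2$ is linear Brownian motion, which we denote by $B$. Throughout we put $\gamma=Hd$ and assume $\gamma<N$. A compact set $E\subset\R^N$ has \emph{positive capacity} for a kernel $k$, with $k(0)=\infty$, if some probability measure $\mu$ on $E$ satisfies
\[
\iint k(|s-t|)\,d\mu(s)\,d\mu(t)<\infty .
\]
For $k(r)=r^{-\gamma}$ we speak of $\gamma$-capacity. This is the quantity that governs the volume of $X(E)$.

\begin{bigtheorem}[Kahane \cite{Kahane}, Hawkes \cite{Hawkes}]\label{thm:volume}
If $E$ has positive $\gamma$-capacity, then $X(E)$ has positive volume almost surely. For linear Brownian motion the converse also holds.
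\end{bigtheorem}

Interior points were obtained under a stronger hypothesis, first by Kaufman for $B$.

\begin{bigtheorem}[Kaufman \cite{Kaufman}, Pitt \cite{Pitt}, Kahane \cite{Kahane,Kahane2}]\label{thm:dim}
If $E$ has Hausdorff dimension greater than $\gamma$, then $X(E)$ covers an open set almost surely.
\end{bigtheorem}

Theorem \ref{thm:dim} was carried over to the Brownian sheet by Mountford \cite{Mountford} and by Khoshnevisan and Xiao \cite{KX}. Shieh and Xiao \cite{SX} gave refined sufficient conditions for a wider class of Gaussian fields. Whether positive $\gamma$-capacity already forces interior points is a question that goes back to Pitt and Kahane; see the discussions in \cite{KX,SX}. To our knowledge it has been open even for $B$. The next theorem answers it in the negative for all $N$, $d$ and $H$, and identifies the correction that the kernel needs.

\begin{theorem}\label{thm:main}
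Let $\phi\colon(0,\infty)\to[1,\infty)$ be non-increasing, and consider
\begin{equation}\label{eq:test}
\int_0^1\frac{dr}{r\,\phi(r)} .
\end{equation}
\begin{itemize}
\item[(i)] Suppose that \eqref{eq:test} converges. If a compact set $E\subset\R^N$ has positive capacity for $\phi(r)r^{-\gamma}$, and $f\colon E\to\R^d$ is continuous, then $(X+f)(E)$ covers an open set almost surely.
\item[(ii)] Suppose that \eqref{eq:test} diverges and $\phi(r)=r^{-o(1)}$ as $r\to0$. Then there is a compact set $E\subset\R^N$ of positive capacity for $\phi(r)r^{-\gamma}$ such that, almost surely, $X(E)$ has positive volume and is nowhere dense.
\end{itemize}
\end{theorem}

Thus the kernel $r^{-\gamma}\log^b(1/r)$ guarantees interior points exactly when $b>1$.

For Brownian motion the same phenomenon occurs on ordinary Cantor sets, where we obtain a necessary and sufficient condition. Let $\ell_0=1$ and $0<\ell_{n+1}\le\ell_n/3$. Start from $[0,1]$ and replace each interval of length $\ell_n$ by its two end subintervals of length $\ell_{n+1}$. The limit is the \emph{symmetric Cantor set} with lengths $(\ell_n)$.

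\begin{theorem}\label{thm:cantor}
Let $E$ be the symmetric Cantor set with lengths $(\ell_n)$, and define $\sigma_n>0$ by $\sigma_n^2=2^{-n}\ell_n^{-1/2}$. Assume that $\sigma_n$ is non-increasing and $\inf_n\sigma_{2n}/\sigma_n>0$. Then, almost surely, $B(E)$ has positive length if and only if $\sum\sigma_n^2<\infty$, and $B(E)$ contains an interval if and only if $\sum\sigma_n<\infty$.
\end{theorem}

The first equivalence is a case of Theorem \ref{thm:volume} and is included for comparison. If $\ell_n=4^{-n}(1+n/L)^{2a}$ with $a>0$ and $L$ large, then $B(E)$ has positive length when $a>1$, but contains an interval only when $a>2$.

The proof of Theorem \ref{thm:main}(i) uses growing weights, which loosely resemble the overlapping cubes that Antunovi\'c, Peres and Vermesi \cite{APV} used to construct drifts making Brownian motion space-filling. The converse statements are proved by searching, one scale after another, for cubes in which the occupation density is low.

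\section{Overlapping densities}

We write $|A|$ for the volume of a set $A$ and $A^\delta$ for its closed $\delta$-neighborhood. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{The standard decomposition}
We use the usual representation of $X$ as a superposition of fields with finite range of dependence. Fix a smooth radial function $\psi\ge0$ on $\R^N$, not identically zero, supported in the ball of radius $1/2$. Put $\Psi=\psi*\psi$. Then $0\le\Psi\le\Psi(0)$, $\Psi(v)=0$ for $|v|\ge1$, and $\Psi(0)-\Psi(v)=O(|v|^2)$. By scaling we can normalize $\psi$ so that
\[
2\int_0^\infty\big(\Psi(0)-\Psi(t/u)\big)u^{2H-1}\,du=|t|^{2H}.
\]
Let $W$ be an $\R^d$-valued white noise on $\R^N\times(0,\infty)$ and set
\[
Y_t=\int\Big[\psi\Big(\frac{t-y}{u}\Big)-\mathbf 1_{\{u\ge1\}}\psi\Big(\frac{-y}{u}\Big)\Big]u^{H-(N+1)/2}\,W(dy,du).
\]
By the normalization, $Y-Y_0$ has the law of $X$. Translations affect neither volume nor interior, so we may work with $Y$.

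For $r\le1$ write $Y=S_r+R_r$, where $R_r$ is the part of the integral with $u<r$. Let $\F_r$ be generated by the noise on $\{u\ge r\}$. The field $S_r$ is smooth and $\F_r$-measurable. The field $R_r$ is independent of $\F_r$, and each of its coordinates has covariance
\[
\varrho_r(s,t)=\int_0^r\Psi\big((s-t)/u\big)u^{2H-1}\,du .
\]
The variance is $c_0r^{2H}$, where $c_0=\Psi(0)/(2H)$. Since $\Psi$ vanishes outside the unit ball, the restrictions of $R_r$ to sets at mutual distance at least $r$ are independent, and
\begin{equation}\label{eq:nondet}
c_0r^{2H}-\varrho_r(s,t)\ge c_0\min(r,|s-t|)^{2H}.
\end{equation}

\begin{lemma}\label{lem:sup}
Fix $\kappa>0$. With probability $1-O(r^2)$ as $r\to0$,
\[
\sup_{[0,1]^N}|R_r|\le r^{H-\kappa}
\qquad\text{and}\qquad
\sup_{[0,1]^N}\|\nabla S_r\|\le r^{H-1-\kappa}.
\]
\end{lemma}

\begin{proof}
The fields $t\mapsto r^{-H}R_r(rt)$ and $t\mapsto r^{1-H}(\nabla S_r)(rt)$ are stationary and Gaussian, and their laws do not depend on $r$. They are continuous by Kolmogorov's criterion, so their suprema over a unit cube have Gaussian tails. Now cover $[0,1]^N$ by $O(r^{-N})$ cubes of side $r$.
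\end{proof}

\subsection{Weighted densities}
In this subsection and in Section \ref{sec:conv} we assume the hypotheses of Theorem \ref{thm:main}(i), and $\mu$ is a probability measure on $E$ of finite energy for $\phi(r)r^{-\gamma}$. After restricting $\mu$ to a unit cube and translating, we may assume $E\subset[0,1]^N$.

\subsubsection{Main idea}
For comparison, in \cite{APV} the cubes of each generation are enlarged, so that they cover their parent with room to spare. The spare room absorbs the Brownian displacement at that scale, and by compactness the covering survives in the limit.

We work with Gaussian bumps of width about $r^H$, centered at $S_r(t)+f(t)$. Their average against $\mu$ is a martingale as $r$ decreases, and it tends to zero outside the image. We want it to stay bounded below on an open set. To create spare room we increase the mass of each bump from one generation to the next. The bump at $t$ gains an amount proportional to the variance it is about to produce, which is a local potential of $\mu$ at $t$. Convergence of \eqref{eq:test} is what makes the total increase finite. Controlling conditional densities through a fine net is familiar from the work of Peres and Rams \cite{PR} and of Shmerkin and Suomala \cite{SS}. Here the growing weights let us manage with lower tails only.

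\subsubsection{Construction}
Let $r_j=2^{-2^j}$ and $\phi_j=\phi(\sqrt N r_j)$. For $j\ge1$, monotonicity shows that the integral of $1/(r\phi(r))$ over $[\sqrt Nr_j,\sqrt Nr_{j-1}]$ is at least $2^{j-1}(\log2)/\phi_j$. Hence $\sum2^j/\phi_j<\infty$. Define $\theta_j$ by
\[
\frac1{\theta_j}=\sum_{i\ge j}\frac{(3/2)^{i-j}}{\phi_i}.
\]
Then
\begin{equation}\label{eq:theta}
\theta_j\le\phi_j,\qquad \theta_{j+1}\ge\tfrac32\theta_j,\qquad
\sum_j\frac{2^j}{\theta_j}\le4\sum_i\frac{2^i}{\phi_i}<\infty .
\end{equation}
The local potentials are
\[
U_j(t)=\int_{|s-t|\le\sqrt Nr_j}|s-t|^{-\gamma}\,d\mu(s).
\]
For $s\ne t$, the sum of $\theta_j$ over those $j$ with $|s-t|\le\sqrt Nr_j$ is at most three times its last term, and so at most $3\phi(|s-t|)$. Since $\mu$ has finite energy, and in particular no atoms, $\sum_j\theta_jU_j(t)<\infty$ for $\mu$-almost every $t$.

Let $C_1$ be the constant in \eqref{eq:pair} below, which depends only on $N,d,H$ and $\psi$. Put
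\[
w_j(t)=1-2^{N-1}C_1\sum_{i\ge j}\theta_iU_i(t).
\]
Choose $j_0$ so that $F=\{t\in E:w_{j_0}(t)\ge1/2\}$ has $\mu(F)>0$. On $F$ we have $1/2\le w_j\le1$ for all $j\ge j_0$.

Let $g_j$ be the density of a centered Gaussian vector in $\R^d$ with covariance $c_0r_j^{2H}$ times the identity. Then $p_j(t,x)=g_j(x-f(t)-S_{r_j}(t))$ is the conditional density of $Y_t+f(t)$ given $\F_{r_j}$. For $j\ge j_0$ define
\[
Z_j(x)=\int_Fw_j(t)\,p_j(t,x)\,d\mu(t).
\]

\subsubsection{Properties of the weighted densities}
The function $Z_j$ is Lipschitz with constant $Cr_j^{-(d+1)}$, because $g_j$ is. The following lemma says that the extra mass pays for the downward fluctuations.

\begin{lemma}\label{lem:overlap}
For every $j\ge j_0$ and $x\in\R^d$,
\[
\E\big[e^{-\theta_jZ_{j+1}(x)}\,\big|\,\F_{r_j}\big]\le e^{-\theta_jZ_j(x)} .
\]
\end{lemma}

\begin{proof}
All expectations in this proof are conditional on $\F_{r_j}$. Tile $\R^N$ by half-open cubes $Q$ of side $r_j$, and write $Z_{j+1}(x)=\sum_QT_Q$, where
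\[
T_Q=\int_{F\cap Q}w_{j+1}(t)\,p_{j+1}(t,x)\,d\mu(t)\ge0 .
\]
Since $\E p_{j+1}(t,x)=p_j(t,x)$,
\begin{equation}\label{eq:mean}
\sum_Q\E T_Q=Z_j(x)+2^{N-1}C_1\theta_j\int_FU_j(t)\,p_j(t,x)\,d\mu(t).
\end{equation}

Let $\xi=S_{r_{j+1}}-S_{r_j}=R_{r_j}-R_{r_{j+1}}$, and let $s\ne t$ lie in the same cube $Q$. Then $\E[p_{j+1}(s,x)p_{j+1}(t,x)]$ is the density of the pair $(\xi_s+G,\xi_t+G')$ at the point
\[
\big(x-f(s)-S_{r_j}(s),\ x-f(t)-S_{r_j}(t)\big),
\]
where $G$ and $G'$ are independent of each other and of $\xi$, and have density $g_{j+1}$. In each coordinate the two members of the pair have variance $v=c_0r_j^{2H}$ and a covariance $\varrho\in[0,\varrho_{r_j}(s,t)]$. By \eqref{eq:nondet}, the conditional variance of the first given the second is
\[
v-\varrho^2/v\ge v-\varrho\ge c_0N^{-H}|s-t|^{2H}.
\]
The second member has density $g_j$. Therefore
\begin{equation}\label{eq:pair}
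\E[p_{j+1}(s,x)p_{j+1}(t,x)]\le C_1|s-t|^{-\gamma}p_j(t,x),
\end{equation}
and, as $w_{j+1}\le1$,
\begin{equation}\label{eq:second}
\sum_Q\E T_Q^2\le C_1\int_FU_j(t)\,p_j(t,x)\,d\mu(t).
\end{equation}

Split the cubes into $2^N$ classes according to the parities of their coordinates. Two cubes of one class are at distance at least $r_j$, so within a class the $T_Q$ are conditionally independent. For $T\ge0$ and $\lambda>0$ we have $\E e^{-\lambda T}\le\exp(-\lambda\E T+\lambda^2\E T^2/2)$. Apply H\"older's inequality to the $2^N$ classes, and then this bound with $\lambda=2^N\theta_j$. We obtain
\[
\E e^{-\theta_jZ_{j+1}(x)}\le\exp\Big(-\theta_j\sum_Q\E T_Q+2^{N-1}\theta_j^2\sum_Q\E T_Q^2\Big).
\]
By \eqref{eq:mean} and \eqref{eq:second} the exponent is at most $-\theta_jZ_j(x)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (convergent case)}\label{sec:conv}

Let $L=d(2d+3)+1$ and $\epsilon_j=L2^j/\theta_j$. These numbers are summable by \eqref{eq:theta}. Lemma \ref{lem:overlap} and Markov's inequality give, for each $x$,
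\[
\P\big(Z_{j+1}(x)<Z_j(x)-\epsilon_j\big)\le e^{-L2^j}\le r_j^L .
\]
The grid of mesh $r_j^{2d+3}$ has at most $(3j)^dr_j^{1-L}$ points in $[-j,j]^d$. Both $Z_j$ and $Z_{j+1}$ are Lipschitz with constant $Cr_j^{-2d-2}$. By the Borel--Cantelli lemma, almost surely, for all large $j$,
\begin{equation}\label{eq:step}
Z_{j+1}(x)\ge Z_j(x)-\epsilon_j-Cr_j\qquad\text{for all }x\in[-j,j]^d .
\end{equation}

Let $K=(Y+f)(E)$, a compact set, and let $K^1$ be its $1$-neighborhood. By Lemma \ref{lem:sup}, almost surely $S_{r_j}\to Y$ uniformly on $E$. This has two consequences. First, $Z_j(x)\to0$ for every $x\notin K$. Second, $\int_{K^1}Z_j\ge\mu(F)/4$ for large $j$, so that
\[
\max_{K^1}Z_j\ge b:=\frac{\mu(F)}{4|K^1|}>0 .
\]
Fix $j$ so large that this holds, that \eqref{eq:step} holds from $j$ on, that $K^1\subset(-j,j)^d$, and that $\sum_{i\ge j}(\epsilon_i+Cr_i)<b/4$. The set
\[
O=\{x\in(-j,j)^d:Z_j(x)>b/2\}
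\]
is open and non-empty. By \eqref{eq:step}, $Z_i(x)>b/4$ for all $x\in O$ and $i\ge j$. Hence $O\subset K$. \qed

\begin{remark}\label{rem:gauge}
Suppose that $E$ has positive Hausdorff measure for the gauge $r^\gamma\log^{-a}(1/r)$, where $a>2$. A Frostman measure on $E$ then has finite energy for $r^{-\gamma}\log^b(1/r)$ whenever $1<b<a-1$. So $(X+f)(E)$ covers an open set almost surely. The example after Theorem \ref{thm:cantor} has positive measure for this gauge with $\gamma=1/2$, and it shows that for Brownian motion $a>2$ cannot be relaxed to $a\ge2$.
\end{remark}

\section{Construction of gaps in the image}

In this section $E\subset[0,1]^N$ is the support of a probability measure $\mu$, and $\nu$ is the image of $\mu$ under $Y$. The support of $\nu$ is $Y(E)$. For a half-open dyadic cube $J\subset\R^d$ let $D(J)=\nu(J)/|J|$. We will pass from a given cube to smaller and smaller ones, lowering $\sqrt D$ by a definite amount each time, until it reaches zero. Scale-by-scale searches for exceptional levels appear in the work of Kesten \cite{Kesten} and Barlow \cite{Barlow} on L\'evy processes.

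\subsection{Sparse sets}
For a compact set $I\subset\R^N$ put $V(I,\delta)=\E|X(I)^\delta|$. Fix $\kappa\in(0,H/2]$.

\begin{definition}\label{def:sparse}
Let $0<r<1$, let $\omega>0$, and let $\delta\le r^{H/2}$ be a power of $2$. We call $E$ \emph{$(r,\delta,M,\omega)$-sparse} if it is the union of $M$ compact \emph{pieces}, each of $\mu$-measure $1/M$, such that:
\begin{itemize}
\item[(i)] the pieces have diameter at most $r$ and mutual distances at least $r$;
\item[(ii)] each piece is a finite union of compact sets $I'$ of diameter at most $\delta r^{1-H+\kappa}$, with $\sum_{I'}V(I',\delta)\le1/(M\omega)$.
\end{itemize}
The dyadic cubes of side $\delta$ in $\R^d$ are then called \emph{cells}.
\end{definition}

By (i), the restrictions of $Y$ to the pieces are conditionally independent given $\F_r$. We will prove the following criterion.

\begin{proposition}\label{prop:gaps}
Suppose that $r_k\to0$ and that, for all large $k$, the set $E$ is $(r_k,\delta_k,M_k,\omega_k)$-sparse with $\omega_k\ge r_k^{H/100}$ and $\delta_k\ge r_{k+1}^{H/4}$. If
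\[
M_k\omega_kr_k^\gamma\to\infty
\qquad\text{and}\qquad
\sum_k\sqrt{\omega_k\log(1/r_k)}=\infty ,
\]
then $X(E)$ is almost surely nowhere dense.
\end{proposition}

We begin by turning condition (ii) into conditional hitting estimates.

\begin{lemma}\label{lem:hit}
There is a constant $C_2$ with the following property. Let $E$ be $(r,\delta,M,\omega)$-sparse, with $r$ small enough and $M\omega r^\gamma\ge C_2$. Then there is an event $\Gamma\in\F_r$ of probability $1-O(r^2)$ on which, for every piece $I$:
\begin{itemize}
\item[(a)] $\diam S_r(I)\le r^{H/2}$;
\item[(b)] the sum of $\P(Y(I)\cap J'\ne\emptyset\mid\F_r)$ over all cells $J'$ is at most $C_2/(M\omega\delta^d)$;
\item[(c)] each term of this sum is at most $1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $u\in\{r,r/2\}$ let $\Gamma_u\in\F_u$ be the event that $\|\nabla S_u\|\le u^{H-1-\kappa}$ on $[0,1]^N$. Put
\[
\Gamma=\Gamma_r\cap\{\P(\Gamma_{r/2}^c\mid\F_r)\le1/4\}.
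\]
By Lemma \ref{lem:sup} and Markov's inequality, $\P(\Gamma^c)=O(r^2)$. Part (a) holds on $\Gamma_r$, since $\kappa\le H/2$.

Take one of the sets $I'$ and a point $t'\in I'$, and put $G_u(I')=R_u(I')^{(2+\sqrt d)\delta}$. On $\Gamma_u$ we have $\diam S_u(I')\le2\delta$. Hence every cell $J'$ that meets $Y(I')$ satisfies the first of the inclusions
\begin{equation}\label{eq:incl}
J'\subset S_u(t')+G_u(I')\subset Y(I')^{(4+\sqrt d)\delta},
\end{equation}
and the second always holds on $\Gamma_u$. The last set has volume at most $C|Y(I')^\delta|$, because a ball of radius $(4+\sqrt d)\delta$ is covered by boundedly many balls of radius $\delta$. Since $G_u(I')$ is independent of $\Gamma_u$ and $\P(\Gamma_u)\ge1/2$, it follows that $\E|G_u(I')|\le CV(I',\delta)$. Therefore
\begin{equation}\label{eq:G}
\sum_{I'}\E|G_u(I')|\le\frac{C}{M\omega}.
\end{equation}

On $\Gamma_r$, at most $\delta^{-d}|G_r(I')|$ cells meet $Y(I')$. As $G_r(I')$ is independent of $\F_r$, part (b) follows from \eqref{eq:G}.

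For (c), let $x$ be the center of $J'$. If $\Gamma_{r/2}$ occurs and $Y(I')$ meets $J'$, then $S_{r/2}(t')\in x-G_{r/2}(I')$ by \eqref{eq:incl}. Given $\F_r$, the vector $S_{r/2}(t')$ is independent of $G_{r/2}(I')$ and has density at most $Cr^{-\gamma}$. So on $\Gamma$,
\[
\P(Y(I)\cap J'\ne\emptyset\mid\F_r)\le\frac14+\frac{C}{M\omega r^\gamma},
\]
which is at most $1/2$ if $C_2$ is large.
\end{proof}

\subsection{Lowering the density}
The next lemma bounds from below the chance that a sum of rare contributions falls short of its mean. It is a standard change of measure argument.

\begin{lemma}\label{lem:tilt}
Let $T_1,\dots,T_m\ge0$ be independent, with sum $T$. Suppose that $q_i=\P(T_i>0)\le1/2$, that $\sum q_i\le\lambda$, and that $\E T\le z$, where $z>0$. Then $\P(T=0)\ge e^{-2\lambda}$, and for $0<\beta\le1$,
\[
\P\big(T\le(1-\beta/4)z\big)\ge\frac{\beta^2}{16}\,e^{-2\beta^2\lambda}.
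\]
\end{lemma}

\begin{proof}
The first claim follows from $1-q_i\ge e^{-2q_i}$. For the second, let
\[
\Xi=\prod_i\frac{1-\beta\mathbf 1_{\{T_i>0\}}}{1-\beta q_i}.
\]
Then $\Xi\ge0$, $\E\Xi=1$, and
\[
\E\Xi^2=\prod_i\Big(1+\frac{\beta^2q_i(1-q_i)}{(1-\beta q_i)^2}\Big)\le e^{2\beta^2\lambda},
\qquad
\E[\Xi T]=\sum_i\frac{1-\beta}{1-\beta q_i}\,\E T_i\le\Big(1-\frac\beta2\Big)z .
\]
By Markov's inequality for the measure $\Xi\,d\P$, the event in question has probability at least $\beta/4$ under that measure. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

A cube contains so many distant cells that one of them realizes this unlikely event.

\begin{lemma}\label{lem:stage}
There is $c_1>0$ with the following property. Let $E$ be $(r,\delta,M,\omega)$-sparse, with $r$ small enough, $M\omega r^\gamma\ge C_2$ and $\omega\ge r^{H/100}$. Let $J_0$ be a dyadic cube of side at most $1$, let $\Delta\ge r^{H/4}$ be a power of $2$, and let $0<a\le r^{-H/100}$. Then, with probability at least $1-r$, every dyadic cube $J\subset J_0$ of side $\Delta$ with $D(J)\le a$ contains a cell $J'$ with
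\[
\sqrt{D(J')}\le\Big(\sqrt a-c_1\sqrt{\omega\log(1/r)}\Big)_+ .
\]
\end{lemma}

\begin{proof}
Put
\[
\eta=r^{H/2},\qquad \epsilon^2=\frac{H\omega\log(1/r)}{3600\,C_2},\qquad \beta=\min(1,\epsilon/\sqrt a).
\]
Then $\exp(-36C_2\epsilon^2/\omega)=r^{H/100}$, and $\beta\ge r^{H/100}$ for small $r$. We will find a cell with $\sqrt{D(J')}\le(\sqrt a-\epsilon/16)_+$.

Choose a point $t_I$ in each piece $I$, and let $\Gamma^*=\Gamma\cap\{\sup_E|R_r|\le\eta\}$. This event has probability $1-O(r^2)$. On it, $Y(I)$ lies within $2\eta$ of $S_r(t_I)$ for every $I$.

Fix $J$, and let $n=|J|/\delta^d$ be the number of its cells. Call a cell of $J$ \emph{inner} if its distance from the complement of $J$ exceeds $4\eta$. At most $Cr^{H/4}n$ cells of $J$ are not inner. For an inner cell $J'$ let
\[
\I(J')=\{I:\dist(S_r(t_I),J')\le2\eta\},
\]
and let $\I$ be the union of these families. They are all $\F_r$-measurable. Define
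\[
T_I(J')=\delta^{-d}\mu\{t\in I:Y_t\in J'\},\qquad T(J')=\sum_{I\in\I(J')}T_I(J').
\]
On $\Gamma^*$ we have $T(J')=D(J')$ for every inner cell, and every piece in $\I$ is mapped into $J$. Thus $\Gamma^*\cap\{D(J)\le a\}$ is contained in the $\F_r$-measurable event
\[
\Omega_J=\Gamma\cap\{\#\I\le Ma|J|\}.
\]

We now condition on $\F_r$ and assume that $\Omega_J$ occurs. For an inner cell put
\[
z(J')=\E[T(J')\mid\F_r],\qquad
u(J')=\frac{\omega}{C_2}\sum_{I\in\I(J')}\P(T_I(J')>0\mid\F_r).
\]
Each piece has mass $1/M$, so the sum of $z(J')$ over the inner cells is at most $\#\I/(M\delta^d)\le an$. By Lemma \ref{lem:hit}(b) the same bound holds for $u$. Call an inner cell \emph{good} if
\[
z(J')+\frac\beta{16}u(J')\le\Big(1+\frac\beta8\Big)a .
\]
At most $n(1+\beta/16)/(1+\beta/8)\le n(1-\beta/18)$ inner cells fail this. So for small $r$ there are at least $\beta n/20$ good cells.

We claim that each good cell satisfies
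\begin{equation}\label{eq:success}
\P\Big(\sqrt{T(J')}\le(\sqrt a-\epsilon/16)_+\,\Big|\,\F_r\Big)\ge\frac{\beta^2}{16}\,r^{H/100}.
\end{equation}
By Lemma \ref{lem:hit}(c), Lemma \ref{lem:tilt} applies to the variables $T_I(J')$, $I\in\I(J')$, with $\lambda=C_2u(J')/\omega$. There are three cases.
\begin{itemize}
\item[(i)] Suppose $\epsilon\ge\sqrt a$. Then $\beta=1$ and $u(J')\le18a\le18\epsilon^2$. So $T(J')=0$ with conditional probability at least $\exp(-36C_2\epsilon^2/\omega)=r^{H/100}$.
\item[(ii)] Suppose $\epsilon<\sqrt a$ and $u(J')\le8a$. Then $2\beta^2\lambda\le16C_2\epsilon^2/\omega$. Take $z=(1+\beta/8)a$ in Lemma \ref{lem:tilt}. We get $T(J')\le(1-\beta/8)a$ with conditional probability at least $\beta^2r^{H/100}/16$.
\item[(iii)] Suppose $\epsilon<\sqrt a$ and $u(J')>8a$. Then $z(J')\le(1-3\beta/8)a$. By Markov's inequality, $T(J')\le(1-\beta/8)a$ with conditional probability at least $\beta/4$.
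\end{itemize}
In the last two cases $(1-\beta/8)a\le(\sqrt a-\epsilon/16)^2$. This proves \eqref{eq:success}.

At most $C(\eta/\delta)^d$ cells lie within $4\eta$ of a given one. We can therefore select, in an $\F_r$-measurable way, at least $c\beta(\Delta/\eta)^d\ge c\beta r^{-H/4}$ good cells at mutual distances greater than $4\eta$. Their families $\I(J')$ are disjoint, so their variables $T(J')$ are conditionally independent. The conditional probability that the event in \eqref{eq:success} fails for all of them is at most
\[
\exp\big(-c\beta^3r^{H/100-H/4}\big)\le\exp\big(-cr^{-H/5}\big).
\]
There are at most $r^{-Hd/4}$ cubes $J$. So the conclusion of the lemma fails with probability at most $O(r^2)+r^{-Hd/4}\exp(-cr^{-H/5})$, which is less than $r$ for small $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gaps}]
Fix a dyadic cube $J_0$ of side at most $1$ and a large $k_0$. Define numbers $a_k$ by
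\[
a_{k_0}=1/|J_0|,\qquad \sqrt{a_{k+1}}=\Big(\sqrt{a_k}-c_1\sqrt{\omega_k\log(1/r_k)}\Big)_+ .
\]
The series diverges, so $a_k=0$ for some $k$. Since $D(J_0)\le a_{k_0}$, some dyadic subcube of side $\delta_{k_0-1}$ also has $D\le a_{k_0}$. Apply Lemma \ref{lem:stage} with $\Delta=\delta_{k-1}$ and $a=a_k$ for $k=k_0,k_0+1,\dots$, as long as $a_k>0$. With probability at least $1-\sum_{k\ge k_0}r_k$, this produces a dyadic subcube of $J_0$ with $D=0$.

The inequalities $r_{k+1}^{H/4}\le\delta_k\le r_k^{H/2}$ give $r_{k+1}\le r_k^2$, so the probability tends to $1$ as $k_0\to\infty$. Thus, almost surely, every dyadic cube contains a dyadic cube of $\nu$-measure zero. The interior of that cube misses the support of $\nu$, which is the compact set $Y(E)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (divergent case)}

Fix an integer $K>4N/\gamma$ and let $\ell_j=2^{-K^j}$. Put $b_j=K^j/\phi(\ell_{j+1})$. The part of \eqref{eq:test} over $[\ell_{j+2},\ell_{j+1}]$ is at most $K^2b_j$, so $\sum b_j=\infty$. Let $\Sigma_j=b_1+\dots+b_j$ and
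\[
\omega_j=K^{-j}(b_j/\Sigma_j)^2 .
\]
By the Abel--Dini theorem,
\begin{equation}\label{eq:AD}
\sum_j\sqrt{K^j\omega_j}=\sum_j\frac{b_j}{\Sigma_j}=\infty,
\qquad
\sum_j\omega_j\phi(\ell_{j+1})=\sum_j\frac{b_j}{\Sigma_j^2}<\infty .
\end{equation}
Also $\omega_j\le1$. Since $\Sigma_j\le2K^j$ and $\phi(r)=r^{-o(1)}$, we have $\omega_j=\ell_j^{o(1)}$. Let $M_j$ be the power of $2^N$ with
\[
1\le M_j\omega_j\ell_j^\gamma<2^N .
\]
For large $j$ the number $m_j=(M_j/M_{j-1})^{1/N}$ is an integer, and $s_j=\ell_{j-1}/m_j$ satisfies
\[
s_j=\ell_j^{\tau+o(1)},\qquad\text{where }\ \tau=\frac\gamma N+\frac1K\Big(1-\frac\gamma N\Big)\in\Big(\frac\gamma N,1\Big).
\]
In particular $\ell_j/s_j\to0$.

Fix a large $j_1$. As the cubes of level $j_1$ take any $M_{j_1}$ disjoint closed cubes of side $\ell_{j_1}$ in $[0,1]^N$, which is possible because $\gamma<N$. For $j>j_1$, divide each cube of level $j-1$ into $m_j^N$ cubes of side $s_j$, and in each of these keep the concentric closed cube of side $\ell_j$. This gives $M_j$ cubes of level $j$. Let $E$ be the limit set, and let $\mu$ give mass $1/M_j$ to each cube of level $j$.

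We first bound the energy of $\mu$. Fix $t\in E$ and $j\ge j_1$, and consider the points $s\in E$ that share a cube of level $j$ with $t$, but not one of level $j+1$. If the centers of their cubes of level $j+1$ differ by $s_{j+1}k$, with $k\in\mathbb Z^N$, then $|s-t|\ge\|k\|_\infty s_{j+1}/2\ge\ell_{j+1}$. These points contribute to $\int\phi(|s-t|)|s-t|^{-\gamma}\,d\mu(s)$ at most
\[
\frac{\phi(\ell_{j+1})}{M_{j+1}}\sum_{0<\|k\|_\infty<m_{j+1}}\Big(\frac{\|k\|_\infty s_{j+1}}2\Big)^{-\gamma}
\le\frac{C\phi(\ell_{j+1})\,m_{j+1}^{N-\gamma}}{M_{j+1}s_{j+1}^\gamma}
=\frac{C\phi(\ell_{j+1})}{M_j\ell_j^\gamma}
\le C\omega_j\phi(\ell_{j+1}).
\]
Points in other cubes of level $j_1$ contribute a bounded amount. By \eqref{eq:AD} the energy is finite. Since $\phi\ge1$, Theorem \ref{thm:volume} shows that $X(E)$ has positive volume almost surely.

It remains to check the hypotheses of Proposition \ref{prop:gaps}. Choose $\kappa\in(0,H/2]$ with $\tau(1-H+\kappa)<1-H$. Let $r_j=s_j/2$, and let $\delta_j$ be the power of $2$ in $(\ell_j^H/2,\ell_j^H]$. As pieces take the intersections of $E$ with the cubes of level $j$, and do not subdivide them. For large $j$ their mutual distances are at least $s_j-\ell_j\ge r_j$, and $\delta_j\le r_j^{H/2}$. Their diameters are at most $\sqrt N\ell_j$, which is less than $r_j$ and, by the choice of $\kappa$, less than $\delta_jr_j^{1-H+\kappa}$. By the scaling property of $X$, each piece $I$ satisfies
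\[
V(I,\delta_j)\le C\ell_j^\gamma\le\frac{C'}{M_j\omega_j}.
\]
So $E$ is $(r_j,\delta_j,M_j,\omega_j/C')$-sparse.

For large $j$ we have $\omega_j/C'\ge r_j^{H/100}$, because $\omega_j=\ell_j^{o(1)}$. We have $\delta_j\ge r_{j+1}^{H/4}$, because $r_{j+1}=\ell_j^{K\tau+o(1)}$ and $K\tau>4$. Moreover $M_j\omega_jr_j^\gamma\ge(r_j/\ell_j)^\gamma\to\infty$. Finally $\log(1/r_j)\ge cK^j$, so the series in Proposition \ref{prop:gaps} diverges by \eqref{eq:AD}. Hence $X(E)$ is almost surely nowhere dense. \qed

\section{Proof of Theorem \ref{thm:cantor}}

Here $N=d=1$ and $H=\gamma=1/2$, and constants may depend on the sequence $(\ell_n)$. Let $\mu$ give mass $2^{-n}$ to each of the $2^n$ intervals of level $n$. The assumptions imply $cn^{-C}\le\sigma_n\le1$ for $n\ge1$. Since $\ell_n=4^{-n}\sigma_n^{-4}$, we have
\begin{equation}\label{eq:ell}
4^{-n}\le\ell_n\le Cn^C4^{-n},\qquad \ell_n/\ell_{n+1}\le4 .
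\end{equation}
To verify sparseness we need a bound on $V$ that takes many scales into account. It comes from the classical first entrance argument.

\begin{lemma}\label{lem:sausage}
Let $I'$ be an interval of level $p$, let $q>p$, and let $0<\delta\le2^{-q}$. Then
\[
V(E\cap I',\delta)\le\frac{C2^{-p}}{\Sigma},\qquad\text{where }\ \Sigma=\sum_{i=p}^{q-1}\sigma_i^2 .
\]
\end{lemma}

\begin{proof}
Call $i\in[p,q)$ a \emph{left step} of $t\in E\cap I'$ if $t$ lies in the left child of its interval of level $i$. Let $E^+$ be the compact set of those $t$ for which the sum of $\sigma_i^2$ over the left steps is at least $\Sigma/2$. The set $E\cap I'$ is the union of $E^+$ and its reflection in the midpoint of $I'$. By time reversal these two sets have the same value of $V$, so it suffices to treat $E^+$.

For $x\in\R$ let $\tau_x=\inf\{t\in E^+:|B_t-x|\le\delta\}$, a stopping time. Suppose it is finite. For each left step $i$ of $\tau_x$, the right child of its interval of level $i$ has mass $2^{-i-1}$ and lies in $(\tau_x,\tau_x+\ell_i]$. These children are disjoint. Since $\delta\le\sqrt{\ell_i}$, we have $\P(|B_u|\le\delta)\ge c\delta\ell_i^{-1/2}$ for all $u\le\ell_i$. The strong Markov property gives
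\[
\E\,\mu\{t\in I':|B_t-x|\le2\delta\}\ge c\,\delta\,\Sigma\;\P(\tau_x<\infty).
\]
Integrate over $x$. The left side becomes $4\delta2^{-p}$, and $\int\P(\tau_x<\infty)\,dx=V(E^+,\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
With probability $2^{-n-1}$, two independent points with law $\mu$ share an interval of level $n$ but not one of level $n+1$. Their distance then lies in $[\ell_n/3,\ell_n]$. So the energy of $\mu$ for $r^{-1/2}$ is at most $C\sum\sigma_n^2$. If this sum converges, $B(E)$ has positive length by Theorem \ref{thm:volume}. If it diverges, Lemma \ref{lem:sausage} with $p=0$ and $q\to\infty$ shows that $\E|B(E)|=0$.

Suppose that $\sum\sigma_n<\infty$. Define $\phi(r)=1/\sigma_n$ for $\ell_{n+1}<r\le\ell_n$, and $\phi(r)=1$ for $r>1$. By \eqref{eq:ell}, the integral \eqref{eq:test} is at most $(\log4)\sum\sigma_n$. The energy of $\mu$ for $\phi(r)r^{-1/2}$ is at most $C\sum\sigma_n^2/\sigma_{n+1}\le C\sum\sigma_n$. By Theorem \ref{thm:main}(i), $B(E)$ contains an interval almost surely.

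Now suppose that $\sum\sigma_n=\infty$. Take $\kappa=1/4$, and for $n=20^k$ put
\[
r_k=\ell_n,\qquad \delta_k=2^{-4n},\qquad M_k=2^n,\qquad \omega_k=c\,n\sigma_n^2,
\]
with a small constant $c$. The pieces are the intersections of $E$ with the intervals of level $n$. They have diameter $\ell_n$ and mutual distances at least $\ell_{n-1}-2\ell_n\ge\ell_n$. Divide each piece according to the intervals of level $3n$. By \eqref{eq:ell}, for large $k$ we have $\ell_{3n}\le\delta_kr_k^{3/4}$ and $\delta_k\le r_k^{1/4}$. Apply Lemma \ref{lem:sausage} with $p=3n$ and $q=4n$. The sum of $V(\cdot,\delta_k)$ over the $2^{2n}$ parts of a piece is at most
\[
\frac{C2^{2n}2^{-3n}}{n\sigma_{4n}^2}\le\frac1{M_k\omega_k}
\]
if $c$ is small, because $\sigma_{4n}/\sigma_n$ is bounded below. So $E$ is $(r_k,\delta_k,M_k,\omega_k)$-sparse.

For large $k$ we have $\omega_k\ge r_k^{1/200}$ and $r_{k+1}^{1/8}\le Cn^C2^{-5n}\le\delta_k$. Also $M_k\omega_kr_k^{1/2}=cn\to\infty$. Finally, $\sqrt{\omega_k\log(1/r_k)}$ is at least a constant times $20^k\sigma_{20^k}$, and these terms have infinite sum by Cauchy condensation. Proposition \ref{prop:gaps} shows that $B(E)$ is almost surely nowhere dense.
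\end{proof}

Theorem \ref{thm:main} decides which of these kernels guarantee interior points, but it does not characterize the individual sets $E$ for which $X(E)$ has them. We do not know such a characterization for arbitrary compact sets. Theorem \ref{thm:cantor} uses the Markov property only in Lemma \ref{lem:sausage}, and a substitute for that lemma would be the natural step towards a version for $H\ne1/2$.

\begin{thebibliography}{99}

\bibitem{APV} T.~Antunovi\'c, Y.~Peres and B.~Vermesi, \emph{Brownian motion with variable drift can be space filling}, Proc. Amer. Math. Soc. \textbf{139} (2011), 3359--3373.

\bibitem{Barlow} M.~T.~Barlow, \emph{Necessary and sufficient conditions for the continuity of local time of L\'evy processes}, Ann. Probab. \textbf{16} (1988), 1389--1427.

\bibitem{Hawkes} J.~Hawkes, \emph{Local properties of some Gaussian processes}, Z. Wahrsch. Verw. Gebiete \textbf{40} (1977), 309--315.

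\bibitem{Kahane} J.-P.~Kahane, \emph{Some Random Series of Functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{Kahane2} J.-P.~Kahane, \emph{Ensembles al\'eatoires et dimensions}, in: Recent Progress in Fourier Analysis (El Escorial, 1983), North-Holland, 1985, 65--121.

\bibitem{Kaufman} R.~Kaufman, \emph{Fourier analysis and paths of Brownian motion}, Bull. Soc. Math. France \textbf{103} (1975), 427--432.

\bibitem{Kesten} H.~Kesten, \emph{L\'evy processes with a nowhere dense range}, Indiana Univ. Math. J. \textbf{25} (1976), 45--64.

\bibitem{KX} D.~Khoshnevisan and Y.~Xiao, \emph{Images of the Brownian sheet}, Trans. Amer. Math. Soc. \textbf{359} (2007), 3125--3151.

\bibitem{Mountford} T.~S.~Mountford, \emph{A relation between Hausdorff dimension and a condition on time sets for the image by the Brownian sheet to possess interior-points}, Bull. London Math. Soc. \textbf{21} (1989), 179--185.

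\bibitem{PR} Y.~Peres and M.~Rams, \emph{Projections of the natural measure for percolation fractals}, Israel J. Math. \textbf{214} (2016), 539--552.

\bibitem{Pitt} L.~D.~Pitt, \emph{Local times for Gaussian vector fields}, Indiana Univ. Math. J. \textbf{27} (1978), 309--330.

\bibitem{SX} N.-R.~Shieh and Y.~Xiao, \emph{Images of Gaussian random fields: Salem sets and interior points}, Studia Math. \textbf{176} (2006), 37--60.

\bibitem{SS} P.~Shmerkin and V.~Suomala, \emph{Spatially independent martingales, intersections, and applications}, Mem. Amer. Math. Soc. \textbf{251} (2018), no.~1195.

\end{thebibliography}

\end{document}
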